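\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\Fluct}{\mathrm{Fluct}}
\newcommand{\Ani}{\mathrm{Ani}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\dv}{\operatorname{div}}
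\newcommand{\br}{\bar r}

\begin{document}
\title[Gaussian Fluctuations on Thin Tori]{Gaussian Fluctuations for the Three-Dimensional Coulomb Gas on Thin Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a central limit theorem for the three-dimensional Coulomb gas with uniform background at any fixed temperature. The gas lives on a flat torus with one or two short sides of length $h\to\infty$. We show that linear statistics varying on a scale $R \gg h$ are asymptotically Gaussian, with the variance predicted by the Stillinger--Lovett sum rule, for all but a vanishing fraction of the choices of the long periods. The ratio $R/h$ may diverge arbitrarily slowly. No assumption is made on phase transitions or on decay of correlations. The proof exchanges two independent samples inside a random domain, which turns convexity of the free energy into concentration of the local stress. In every dimension $d \geq 3$, the same estimate lowers the bound on smooth fluctuations from $N^{1-2/d}$ to $N^{1-5/(2d)}$ for most tori of bounded aspect ratio. The central limit theorem on a cubic torus is the borderline case of the method, and we do not prove it.
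\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setting.}
Let $d \geq 3$ and $\g(x) = |x|^{2-d}$, so that $-\Delta \g = c_d\delta_0$. On a flat torus $\T$ of volume $V$, let $G$ be the mean zero solution of $-\Delta G = c_d(\delta_0 - V^{-1})$. The Coulomb gas with uniform background at inverse temperature $\beta>0$ is the measure
\begin{equation}
\P(dX_N) = \frac{1}{Z_N}\, e^{-\beta \cH(X_N)}\, \frac{dX_N}{V^N}, \qquad \cH(X_N) = \sum_{i<j} G(x_i - x_j),
\end{equation}
on $\T^N$. We identify $X_N$ with $X = \sum_i \delta_{x_i}$, and we set
$$
\rho = N/V, \qquad \mu = X - \rho\, dx, \qquad \Fluct(f) = \int f\, d\mu, \qquad \varphi = G * X.
$$
The density $\rho$ will be of order one and $\beta$ will be fixed. Thus the gas is on the blown-up scale, and it may be strongly coupled.

Screening \cite{M88} suggests that for slowly varying $f$, the variable $\Fluct(f)$ is approximately Gaussian with variance
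\begin{equation} \label{e.s}
s(f)^2 = \frac{1}{\beta c_d}\int_{\T} |\nabla f|^2 .
\end{equation}
Equivalently, the potential $\varphi$ should look on large scales like the Gaussian free field with covariance $\beta^{-1}G$. The variance formula is the Stillinger--Lovett sum rule. For $d=2$ the prediction is a theorem at all temperatures, while for $d=3$ it is a basic open problem.

Our tori have $m$ long directions and $d-m$ short ones, where $1 \leq m \leq d$. Write $x = (x',x'') \in \R^m\times\R^{d-m}$. For an invertible $m \times m$ matrix $A$, let
\begin{equation}
\T = \T_A = (\R^m / LA\Z^m) \times (\R/h\Z)^{d-m}, \qquad N = \lfloor L^m h^{d-m} \rfloor .
\end{equation}
The matrix $A$ ranges over a fixed compact set $\fA \subset GL_m(\R)$, which carries Lebesgue measure $dA$. When $m=1$, choosing $A$ just means choosing the length of the long side. We always assume that
\begin{equation} \label{e.M}
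M := L/h \quad \text{satisfies} \quad 1 \leq M^{d+2} \leq h.
\end{equation}
The upper bound on $M$ keeps the Green function estimates simple. The case of most interest is that of $M$ large and fixed, or growing very slowly.

\subsection{A model computation.} \label{s.model}
We first sketch the main idea. Integration by parts writes $\Fluct(f)$ as a nearly Gaussian term plus an average of the microscopic stress against $\nabla^2 f$. The difficulty is to show that stress averages are concentrated when nothing is known about correlations.

Let $\cH_t$ be the energy after both the torus and the points are deformed by a linear map $e^{tB}$. Let $Z_N(t)$ be its partition function, and let $T = \partial_t \cH_t|_{t=0}$ be the total stress. The function $\log Z_N(t)$ has size $O(N)$ and is convex up to a correction $O(Nt^2)$. Hence, for most tori,
$$
\Lambda := \log Z_N(t) + \log Z_N(-t) - 2\log Z_N(0) = O(Nt^2).
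$$
This concentrates the \emph{total} stress. What we need, however, is the difference between the stress in a domain $D$ and in its complement, and no parameter of the model is conjugate to that difference.

Take two independent samples $X$ and $X'$, and exchange the points that lie outside $D$. Call the new configurations $Y$ and $Y'$. The exchange preserves the reference measure. If we ignore the change in the number of points, we therefore have
\begin{equation} \label{e.model1}
\E \exp\big(-\beta[\cH_{t}(Y) + \cH_{-t}(Y') - \cH(X) - \cH(X')]\big) \leq e^{\Lambda},
\end{equation}
and likewise with $t$ replaced by $-t$. Let $\cC = \cH(Y) + \cH(Y') - \cH(X) - \cH(X')$ be the cost of the exchange. Jensen's inequality and a Taylor expansion give
\begin{equation} \label{e.model2}
t\, \E|T(Y) - T(Y')| \lesssim \Lambda + \E\, \cC + Nt^2 + 1.
\end{equation}
The difference $T(Y) - T(Y')$ measures precisely the imbalance of stress between $D$ and $D^c$. If $D$ varies on scale $R$, one hopes that $\E\,\cC$ is of the order of its surface area $N/R$. The choice $t = R^{-1/2}$ then shows that stress averages on scale $R$ fluctuate by at most $R^{-1/2}$.

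For the Coulomb interaction the bound on $\cC$ is delicate. A flat cut parallel to a lattice plane of a crystal leaves a charged sheet, whose energy far exceeds its area. We avoid this by making $\partial D$ a random curved surface. The averaged cost is then a quadratic form in $\varphi$ with an integrable kernel, and we control $\varphi$ by isotropic averaging in the sense of Thoma \cite{T24}.

Exchanging parts of two samples is a classical device; see for instance \cite{Sh05}. So is the use of convexity to obtain concentration at generic parameters \cite{AW90,GG98}. Here the two are combined so that a homogeneous parameter controls an inhomogeneous observable.

\subsection{Gaussian fluctuations.}
In dimension two, the central limit theorem was proved for $\beta=2$ in \cite{RV07,AHM11} and for every $\beta$ in \cite{LS18,BBNY19}. Those results benefit from the fact that a bounded stress contributes only $O(1)$ to $\Fluct(f)$, which is already the Gaussian size.

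For the confined gas in $d\geq3$, Serfaty \cite{S23} proved that smooth fluctuations on scale $R$ are $O(R^{d-2})$, building on the local laws of \cite{AS21}. The conjectured order is $R^{(d-2)/2}$. She also obtained a central limit theorem conditionally on the absence of a phase transition and on a rate in the free energy expansion that is better than the known one. More recently, Gaussian fluctuations have been obtained for Riesz gases with small exponent \cite{PS25} and for Coulomb dynamics in the mean-field scaling \cite{WZ26}. A fluid phase of the planar gas is constructed in \cite{BL26}, and hyperuniformity of limit processes in dimensions two and three is treated in \cite{LR26}. We know of no earlier central limit theorem for a strongly coupled gas with uniform background in which all three sides grow at nearly the same rate.

Let $R = L/n$ for an integer $1 \leq n \leq M$, so that $h \leq R \leq L$. We say that a smooth function $f$ on $\T_A$ has \emph{scale $R$} if it depends only on $x'$, satisfies $|\nabla^j f| \leq R^{-j}$ for $0 \leq j \leq 6$, and vanishes unless $x'$ lies in some fixed translate of $RA[0,1]^m$. The last condition is void when $R=L$. Let
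$$
N_R = R^m h^{d-m},
$$
which is the order of the number of points seen by $f$. We write $d_W$ for the $1$-Wasserstein distance between the laws of two real random variables, and $\xi$ for a standard Gaussian.

\begin{theorem}[Gaussian approximation] \label{t.main}
Fix $d \geq 3$, $1 \leq m \leq d$, $\beta>0$ and $\fA$. There are constants $C$ and $h_0$ with the following property. For all $h \geq h_0$ and all $L,R$ as above, there is a function $\cK : \fA \to [1,\infty)$ with
\begin{equation} \label{e.K}
\int_{\fA} \cK(A)\, dA \leq C
\end{equation}
such that, for every $A \in \fA$ and every $f$ of scale $R$ with $s(f) \geq 1$,
\begin{equation} \label{e.main}
d_W\big(\Fluct(f),\, s(f)\xi\big) \leq C\, \cK(A)\, N_R R^{-5/2}.
\end{equation}
If $R = L$, the same bound holds for $\big|\, \|\Fluct(f)\|_{L^2(\P)} - s(f) \big|$.
\end{theorem}

For a fixed profile, $s(f)$ is of order $N_R^{1/2}/R$. The error in \eqref{e.main} is thus smaller than $s(f)$ as soon as $N_R \ll R^3$. In dimension three, any thinning of the torus achieves this.

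\begin{corollary}[Central limit theorem in dimension three] \label{c.clt}
Let $d=3$, $m \in \{1,2\}$ and $\beta>0$. Let $F$ be a nonconstant smooth function which is compactly supported in $(0,1)^m$ or, if $R=L$, is $\Z^m$-periodic. Set $f(x) = F(A^{-1}x'/R)$. Then for $h$ large enough,
\begin{equation} \label{e.clt}
\int_{\fA} d_W\Big(\frac{\Fluct(f)}{s(f)},\, \xi\Big)\, dA \leq C_F \Big(\frac hR\Big)^{\frac{3-m}{2}} .
\end{equation}
If $h \to \infty$ and $R/h \to \infty$, at any rate compatible with \eqref{e.M}, there are sets of matrices of measure tending to zero, independent of $F$, outside of which $\Fluct(f)/s(f)$ converges in law to $\xi$. If $R=L$, its variance also converges to $1$ outside these sets.
\end{corollary}
\begin{proof}
A fixed multiple of $f$ has scale $R$, and $s(f)^2 \asymp N_R/R^2 \geq h^2/R \to \infty$. Divide \eqref{e.main} by $s(f)$, use $N_R/R^3 = (h/R)^{3-m}$, and integrate using \eqref{e.K}. For the exceptional sets take $\{\cK > (R/h)^{1/4}\}$.
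\end{proof}

Since $\int \varphi w = \Fluct(G*w)$, the case $R=L$ says that the potential, averaged over the short directions and rescaled, converges to the $m$-dimensional Gaussian free field in the sense of finite-dimensional distributions. The bound \eqref{e.clt} is also informative for tori of \emph{fixed} shape. As $N\to\infty$ with aspect ratio $M$, the mean distance to the Gaussian law stays below $C_FM^{-1/2}$ for a slab and $C_FM^{-1}$ for a rod.

Taking $m=d$ and $h=R=L$ gives a bound in all dimensions.

\begin{corollary} \label{c.cube}
Let $d \geq 3$ and $\T = \R^d/LA\Z^d$, and let $f(x) = F(A^{-1}x/L)$ with $F$ smooth and periodic. Then for $L$ large enough,
$$
\int_{\fA} \|\Fluct(f)\|_{L^2(\P)}\, dA \leq C_F\, N^{1-\frac{5}{2d}} .
$$
\end{corollary}
\begin{proof}
Apply the last assertion of Theorem \ref{t.main}, and note that $s(f) \leq C_FN^{\frac12-\frac1d} \leq C_F N^{1-\frac5{2d}}$.
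\end{proof}

\begin{remark}
The periodic analogue of the bound of \cite{S23} is $\Fluct(f) = O(N_RR^{-2})$; see \eqref{e.linear}. Using a bound of that size for the stress term would give Gaussian fluctuations only for $N_R \ll R^2$. In dimension three this never holds for a slab, and it requires $R \gg h^2$ for a rod. Corollary \ref{c.clt} rests on the additional factor $R^{-1/2}$.
\end{remark}

\begin{remark}
These results fall short of the full conjecture in three ways. First, for $d=m=3$ the error in \eqref{e.main} has the same order as $s(f)$, so we obtain no central limit theorem on a cube. Second, we must discard a small set of periods $A$, which depends on $h$, $L$ and $R$. Some exception is natural, since the Gaussian law is not expected to hold at a first-order phase transition. Third, we treat the periodic gas and not the gas in a confining potential.
\end{remark}

\subsection{Concentration of the stress.} \label{s.stress}
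We now state the estimate behind Theorem \ref{t.main}. We regard an $m\times m$ matrix $B$ as acting on $\R^d$, by zero on the short directions. For $z \in \T_A$, define
$$
G_t(z) = G^{\,e^{tB}\T_A}(e^{tB}z), \qquad \cH_t(X) = \sum_{i<j}G_t(x_i-x_j), \qquad K_B = \partial_t G_t|_{t=0},
$$
where the superscript indicates the torus whose Green function is used. The kernel $K_B$ is even, has mean zero, and is linear in $B$. For a function $K(x,y)$ and a measure $\lambda$ on $\T\times\T$, we write $\langle K,\lambda\rangle$ for the integral of $K$ over $\{x \neq y\}$. The stress averaged against a function $\theta$ is
\begin{equation}
\cW_B(\theta) = \tfrac12 \big\langle K_B(x-y)\theta(y),\, \mu\otimes\mu \big\rangle .
\end{equation}

\begin{theorem} \label{t.stress}
In the setting of Theorem \ref{t.main}, there is a function $\cK \geq 1$ satisfying \eqref{e.K} with the following property. Let $A \in \fA$, and let $\cF$ be a finite family of smooth mean zero functions on $\T_A$ with $|\nabla^j\theta| \leq R^{-j}$ for $0\leq j\leq 4$. Suppose that $\log|\cF| \leq N/R$. Then for all $B$,
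$$
\Big\| \max_{\theta\in\cF} |\cW_B(\theta)| \Big\|_{L^2(\P)} \leq C\,|B|\,\cK(A)\, N R^{-1/2}.
$$
\end{theorem}

The maximum over $\cF$ is what allows us to reach scales $R$ below $L$.

\subsection{Notation.}
Constants $C,c>0$ depend only on $d$, $\beta$, $\fA$, and any displayed order of derivative or moment. We assume that $h$ is large. The estimates of Section \ref{s.apriori} hold uniformly for $A$ in any fixed compact subset of $GL_m(\R)$, and we also use them on compact sets slightly larger than $\fA$. Note that $V \asymp N \asymp M^mh^d$.

For $z \in \T$, we let $r = r(z)$ be the distance from $z$ to $0$, and $\br = \min(r,h)$. For functions of $(x,y)$ we take $z = x-y$, and $\nabla^j$ then denotes derivatives in both variables. We fix $c_0 \in (0,1]$ such that the injectivity radius of $\T$ exceeds $c_0h$. We fix a smooth radial cutoff $0\leq\chi\leq1$, equal to $1$ on $B_{1/2}$ and supported in $B_1$, and set $\chi_\ell = \chi(\cdot/\ell)$. Sums over $q$ run over the dual lattice of $\T$, and $\hat X(q) = \sum_j e^{-iq\cdot x_j}$. Finally, $\|\cdot\|_2$ is the norm in $L^2(\P)$. We often use that $\P$ is translation invariant, so that $\E\mu = 0$.

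\section{Energy and Potential Estimates} \label{s.apriori}
In this section we collect the estimates that hold for every $A$. The goal is Proposition \ref{p.forms}, which bounds quadratic forms in $\mu$.

\subsection{The Green function.}
There are no nonzero dual vectors of length less than $c/L$. The number of those of length at most $u$ is $O((Lu)^m)$ for $u \leq 1/h$, and $O(Vu^d)$ for $u \geq 1/h$. Summing over dyadic shells gives, for $j \geq 0$, $p > d+j$ and $1 \leq \ell \leq h$,
\begin{equation} \label{e.sum}
\frac1V \sum_{q\neq0} |q|^{j-2}(1+\ell|q|)^{-p} \leq C\big(Mh^{2-d-j} + \ell^{2-d-j}\big).
\end{equation}
Let $|B| \leq 1$, $|t|\leq1$ and $\g_t(z) = \g(e^{tB}z)$. The nonzero Fourier coefficients of $G_t$ are the values of the Fourier transform of $\g_t$ on $\R^d$. Hence, for $1 \leq \ell \leq c_0h$,
\begin{equation} \label{e.split}
G_t(z) = \chi_\ell(z)\g_t(z) - \frac1V\int \chi_\ell\g_t + \frac1V\sum_{q\neq0}\Gamma_{t,\ell}(q)e^{iq\cdot z},
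\end{equation}
where $\Gamma_{t,\ell}$ is the Fourier transform of $(1-\chi_\ell)\g_t$. By scaling, and by smoothness of $(1-\chi)\g_t$,
\begin{equation} \label{e.Gamma}
|\partial_t^i \Gamma_{t,\ell}(q)| \leq C_p |q|^{-2}(1+\ell|q|)^{-p} \qquad \text{for } i \leq 2 \text{ and all } p.
\end{equation}
Taking $\ell = c_0h$ and writing $\chi_* = \chi_{c_0h}$, we obtain
\begin{equation} \label{e.green}
G_t = \chi_*\g_t + S_t, \qquad |\partial_t^i\nabla^j S_t| \leq C Mh^{2-d-j} \quad (i\leq2,\ j \leq 5).
\end{equation}

Fix a smooth radial probability density $\eta_0$, supported in $\overline{B_1}$ and positive in $B_1$. Set $\eta = \eta_0*\eta_0$ and $v = \g - \eta*\g$. Then $\hat\eta \geq 0$. By Newton's theorem, $v$ is supported in $\overline{B_2}$ and $v \geq c\,\g\1_{B_1}$. Comparing Fourier coefficients gives
\begin{equation} \label{e.newton}
G - \eta*G = v - \frac1V\int v .
\end{equation}

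\subsection{Energy and partition functions.}
For a configuration $X$ of $n$ points, let
$$
I_i = \sum_{j\neq i} \g(x_i-x_j)\1_{r(x_i-x_j)\leq1}.
$$
A set of diameter at most $1$ that contains $x_i$ contains at most $1+I_i$ points.

\begin{lemma} \label{l.energy}
For every configuration of $n \leq 2N$ points, every $|B|\leq1$ and every $|t| \leq 1$,
$$
n + \sum_i I_i + |\partial_t^2\cH_t(X)| \leq C\big(\cH(X) + Cn\big).
$$
\end{lemma}
\begin{proof}
By \eqref{e.newton},
$$
\cH(X) = \sum_{i<j}v(x_i-x_j) - \frac{n(n-1)}{2V}\int v + \frac{c_d}{2V}\sum_{q\neq0}\frac{\hat\eta(q)}{|q|^2}\big(|\hat X(q)|^2 - n\big).
$$
Using \eqref{e.sum} with $\ell=1$, and $\hat\eta \geq 1/2$ near the origin, we find
\begin{equation} \label{e.onsager}
n + \sum_i I_i + \frac1V\sum_{0<|q|\leq c}\frac{|\hat X(q)|^2}{|q|^2} \leq C(\cH(X)+Cn).
\end{equation}
The inverse Fourier transform of $(1+|q|^2)^{-d}$ is bounded and decays exponentially. Partitioning $\T$ into cells of diameter at most $1$ and volume at least $c$, we deduce
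$$
\frac1V\sum_q \frac{|\hat X(q)|^2}{(1+|q|^2)^d} \leq C\sum_{\text{cells}} X(\text{cell})^2 \leq C\sum_i(1+I_i).
$$
Now differentiate \eqref{e.split} twice in $t$, with $\ell=1$, and sum over pairs. The first term contributes at most $C\sum_i I_i$, and the second at most $Cn$. By \eqref{e.Gamma} and \eqref{e.sum}, the third contributes at most $Cn$ plus a constant times the two Fourier sums just estimated.
\end{proof}

Let $Z_n$ and $\E_n$ be the partition function and the expectation for $n$ points on the same torus, with $Z_0=1$. Let $\varphi_i = \varphi - G(\cdot-x_i)$ be the potential of the points other than $x_i$.

\begin{lemma} \label{l.ratio}
For $0 \leq n < 2N$ we have $0 \leq \log Z_{n+1} - \log Z_n \leq C$. Moreover,
\begin{equation} \label{e.exp}
\E\, e^{-\beta\varphi(x)} \leq C, \qquad \E\, e^{\beta\varphi_i(x_i)} \leq 1, \qquad \E\, e^{\beta\cH} \leq 1.
\end{equation}
\end{lemma}
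\begin{proof}
Inserting or deleting a point gives
$$
\frac{Z_{n+1}}{Z_n} = \E_n e^{-\beta\varphi(x)}, \qquad \frac{Z_n}{Z_{n+1}} = \E_{n+1}e^{\beta\varphi_1(x_1)} .
$$
Apply Jensen's inequality to both. In the first, $\E_n\varphi(x)=0$. In the second, Lemma \ref{l.energy} gives $\E_{n+1}\varphi_1(x_1) = 2\E_{n+1}\cH/(n+1) \geq -C$. This proves the bounds on the ratio and the first two bounds in \eqref{e.exp}. Finally, $\E e^{\beta\cH} = 1/Z_N \leq 1$.
\end{proof}

In particular,
\begin{equation} \label{e.H}
0 \leq \log Z_N \leq CN, \qquad \E\cH \leq 0, \qquad \|\cH_+\|_2 \leq C.
\end{equation}

\subsection{Moments of the potential.}
The next proposition combines \eqref{e.exp} with the mean value inequality on which isotropic averaging is based. Arguments of this kind for the confined gas appear in \cite{T24,T25}.

\begin{proposition} \label{p.potential}
For each $p\geq1$ and $x \in \T$, the variables
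$$
\Phi(x) = \int_{B_1(x)}|\varphi| \qquad\text{and}\qquad I(x) = \sum_{x_i\in B_1(x)}(1+I_i)
$$
have $p$th moments bounded by $C_p$.
\end{proposition}
\begin{proof}
Write $\varphi_- = \max(-\varphi,0)$, and let
$$
J_i = 1 + \varphi_i(x_i)_+ + \int_{B_4(x_i)}\varphi_- .
$$
By Lemma \ref{l.energy} and \eqref{e.H}, we have $\E\sum_i(1+I_i) \leq CN$. Translation invariance then gives $\E X(B_4(y))^2 \leq C$. By \eqref{e.exp} and the Cauchy--Schwarz inequality,
\begin{equation} \label{e.J}
\E\sum_i J_i^p \leq C_pN + C_p\int_\T \E\big[X(B_4(y))\,\varphi_-(y)^p\big]dy \leq C_pN.
\end{equation}

Let $u = \eta*\varphi$. By \eqref{e.newton} and $|\eta*G(0)|\leq C$,
$$
\varphi_i(x_i) = \sum_{j\neq i}v(x_i-x_j) + u(x_i) + O(1).
$$
Since $u_- \leq \eta*\varphi_-$, it follows that $1+I_i \leq CJ_i$. For a ball $b$ of diameter $1$, we therefore have
$$
\Big(\sum_{x_i\in b}(1+I_i)\Big)^p \leq X(b)^{p-1}\sum_{x_i\in b}(1+I_i)^p \leq C_p\sum_{x_i\in b}J_i^{2p-1}.
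$$
Averaging over the center of $b$ and using \eqref{e.J} bounds the moments of $I(x)$.

Next, $\Delta\varphi_i \leq C$, so the average of $\varphi_i$ over $B_4(x_i)$ is at most $\varphi_i(x_i)+C$. Hence $\int_{B_4(x_i)}\varphi_+ \leq CJ_i$, and so $u \leq CJ_i$ on $B_2(x_i)$. Since $-\Delta u = c_d(\eta*X-\rho)$, we have
$$
c_d\int u_+^p\,(\eta*X-\rho) = p\int_{\{u>0\}} u^{p-1}|\nabla u|^2 \geq 0 .
$$
Thus $\rho\int u_+^p \leq C_p\sum_iJ_i^p$, which gives $\E u_+(x)^p \leq C_p$. The moments of $u_-$ are bounded by \eqref{e.exp}. Finally, \eqref{e.newton} gives $\int_{B_1(x)}|\varphi-u| \leq C(1+X(B_3(x)))$, and the bound on $\Phi$ follows.
\end{proof}

Since $c_d\mu = -\Delta\varphi$, a smooth function $w$ with the same support restriction as a function of scale $R$ satisfies
\begin{equation} \label{e.linear}
\|\Fluct(w)\|_2 \leq CN_R\|\Delta w\|_{L^\infty}.
\end{equation}

\subsection{Quadratic forms.}
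We call a kernel $K(x,y)$ \emph{admissible} if it is smooth off the diagonal and
\begin{equation} \label{e.adm}
|\nabla^jK| \leq \Big(1+\frac{Mr}{h}\Big)\br^{\,3-d-j} \qquad \text{for } 0\leq j\leq4.
\end{equation}
Near the diagonal, such a kernel is one order less singular than $G$.

\begin{proposition} \label{p.forms}
There is a function $\cQ(X) \geq 0$ with $\|\cQ\|_2 \leq CN$ such that $|\langle K,\mu\otimes\mu\rangle| \leq \cQ(X)$ for all admissible $K$ simultaneously.
\end{proposition}
\begin{proof}
Split $K = \chi(z)K + (1-\chi(z))K$. The first part is bounded by $C\g\1_{r\leq1}$. Its integral against $(X+\rho\,dx)^{\otimes2}$ off the diagonal is at most $C\int_\T(1+I(x))\,dx$.

In the second part, substitute $\mu = -c_d^{-1}\Delta\varphi$ and integrate by parts in both variables. By \eqref{e.adm},
$$
\big|\Delta_x\Delta_y[(1-\chi)K]\big| \leq C\omega(z), \qquad \omega = \Big(1+\frac{Mr}h\Big)(1+\br)^{-d-1}.
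$$
The function $\omega$ changes by at most a constant factor when $z$ moves by $2$. The second part therefore contributes at most $C\iint\omega(x-y)\Phi(x)\Phi(y)\,dx\,dy$.

Let $\cQ$ be the sum of the two bounds. Considering $r \leq h$ and $h<r\leq CL$ separately, we get
$$
\int_\T\omega \leq C\Big(1+\frac{M\log h}{h}\Big) + CVM^2h^{-d-1} \leq C,
$$
where we used \eqref{e.M}. Proposition \ref{p.potential} now gives $\|\cQ\|_2 \leq CV$.
\end{proof}

\section{Exchanging Two Samples}
In this section we prove Theorem \ref{t.stress}. By linearity, we may assume that $B$ is one of the $m^2$ elementary matrices $E_{jl}$, defined by $E_{jl}z = z_le_j$. Throughout,
$$
t = R^{-1/2}, \qquad T(X) = \partial_\tau\cH_\tau(X)|_{\tau=0} = \tfrac12\langle K_B, X\otimes X\rangle .
$$

\subsection{Generic periods.}
Write $Z_n(A)$ for the partition function on $\T_A$. The partition function of $\cH_{\pm t}$ is then $Z_n(e^{\pm tB}A)$. Define
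\begin{align*}
\Lambda_B(A) &= \log Z_N(e^{tB}A) + \log Z_N(e^{-tB}A) - 2\log Z_N(A), \\
\cK(A) &= 1 + \frac RN\sum_{j,l=1}^m \Lambda_{E_{jl}}(A)_+ .
\end{align*}

\begin{lemma} \label{l.generic}
The function $\cK$ satisfies \eqref{e.K}.
\end{lemma}
\begin{proof}
By Jensen's inequality, Lemma \ref{l.energy} and \eqref{e.H},
$$
\Lambda_B \geq -\beta\,\E[\cH_t+\cH_{-t}-2\cH] \geq -Ct^2N.
$$
Fix a smooth compactly supported function $w \geq \1_{\fA}$ on $GL_m(\R)$. Let $d\lambda$ be left Haar measure, which is comparable to $dA$ on compact sets. By invariance and \eqref{e.H},
$$
\int w\Lambda_B\,d\lambda = \int\big[w(e^{tB}A)+w(e^{-tB}A)-2w(A)\big]\log Z_N(A)\,d\lambda(A) \leq Ct^2N.
$$
Hence $\int_\fA(\Lambda_B)_+\,d\lambda \leq \int w(\Lambda_B+Ct^2N)\,d\lambda \leq CN/R$.
\end{proof}

\subsection{The exchange inequality.}
Let $X$ and $X'$ be independent samples of $\P$, and let $\sigma:\T\to\{-1,1\}$ be measurable. Define configurations $Y$ and $Y'$ by
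$$
Y+Y' = X+X', \qquad Y-Y' = \sigma\,(X-X').
$$
In words, the two samples are exchanged on $\{\sigma=-1\}$. Let
$$
\nu = Y(\T)-N, \qquad \cC = \cH(Y)+\cH(Y')-\cH(X)-\cH(X').
$$
Put $\mu' = X'-\rho\,dx$, so that $X-X' = \mu-\mu'$ has total mass zero. Expanding the quadratic forms gives the identities
\begin{align}
\cC &= \tfrac14\big\langle (\sigma(x)\sigma(y)-1)G(x-y),\,(\mu-\mu')^{\otimes2}\big\rangle, \label{e.cost}\\
\nu^2 &= \tfrac14\big\langle \sigma(x)\sigma(y)-1,\,(\mu-\mu')^{\otimes2}\big\rangle, \label{e.nu}\\
T(Y)-T(Y') &= \tfrac12\big\langle K_B(x-y)\sigma(y),\,(X+X')\otimes(X-X')\big\rangle. \label{e.Tdiff}
\end{align}
The following is the rigorous form of the model computation.

\begin{proposition} \label{p.exchange}
There is a constant $C_1$ such that, for every deterministic $\sigma$, the variable
$$
\Xi_\sigma = \beta t\,|T(Y)-T(Y')| - \Lambda_B - \beta\cC - C_1|\nu| - C_1t^2\big(\cC+\cH(X)+\cH(X')+C_1N\big)
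$$
satisfies $\E\,e^{\Xi_\sigma} \leq C$.
\end{proposition}
\begin{proof}
Let $\Pi$ be the Poisson process of intensity $\rho$ on $\T$, and let $\pi_n = e^{-N}N^n/n!$. The law of $X$ has density $\1_{X(\T)=N}\,e^{-\beta\cH}/(\pi_NZ_N)$ with respect to $\Pi$. The map $(X,X')\mapsto(Y,Y')$ preserves $\Pi\otimes\Pi$. We change variables by this map and keep only the constraint that $Y$ and $Y'$ have $2N$ points in total. This gives
\begin{multline*}
\E\exp\Big(-\beta\big[\cH_t(Y)+\cH_{-t}(Y')-\cH(X)-\cH(X')\big]-C_1|\nu|\Big)\\
\leq \sum_{|j|\leq N}e^{-C_1|j|}\,\frac{\pi_{N+j}\pi_{N-j}}{\pi_N^2}\cdot\frac{Z_{N+j}(e^{tB}A)\,Z_{N-j}(e^{-tB}A)}{Z_N(A)^2}.
\end{multline*}
The first fraction is at most $1$. By Lemma \ref{l.ratio}, the second is at most $e^{\Lambda_B+C|j|}$. For $C_1$ large, the sum is therefore at most $Ce^{\Lambda_B}$. The same holds with $t$ replaced by $-t$.

By Taylor's formula and Lemma \ref{l.energy},
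$$
\cH_{\pm t}(Y)+\cH_{\mp t}(Y') \leq \cH(Y)+\cH(Y') \pm t\big(T(Y)-T(Y')\big) + Ct^2\big(\cH(Y)+\cH(Y')+CN\big),
$$
and the last bracket is nonnegative. Insert this in the two exponential bounds and add them.
\end{proof}

\subsection{A random domain.}
We now choose $\sigma$ at random. Its correlation with an auxiliary variable should reproduce a given function $\theta$, while the probability that it separates two points should be a regular kernel.

\begin{lemma} \label{l.domain}
There are an auxiliary probability space, a variable $U$ on it, and a constant $c_*\geq c$, with the following property. For every smooth $\theta$ with $|\nabla^j\theta|\leq R^{-j}$ for $0\leq j\leq4$, there is a random function $\sigma_\theta:\T\to\{-1,1\}$ on this space such that
\begin{equation} \label{e.mean}
\E[\cos U\,\sigma_\theta(x)] = c_*\theta(x),
\end{equation}
and such that $p_\theta(x,y) = \P(\sigma_\theta(x)\neq\sigma_\theta(y))$ is smooth off the diagonal, with
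\begin{equation} \label{e.p}
|\nabla^jp_\theta| \leq C\,\frac rR\,\br^{\,-j} \qquad\text{for } 0\leq j\leq4.
\end{equation}
\end{lemma}
\begin{proof}
Recall that $R = L/n$. Let $\vartheta_j(x) = 2\pi(A^{-1}x')_j/L$ for $j\leq m$, and $\vartheta_j(x) = 2\pi x_j/h$ for $j>m$. Let $\zeta$ be the centered stationary Gaussian trigonometric polynomial with covariance
$$
\E\,\zeta(z)\zeta(0) = \sum_{j\leq m}\frac1n\sum_{l=1}^n\cos(l\vartheta_j(z)) + \frac{h^2}{R^2}\sum_{j>m}\cos\vartheta_j(z).
$$
Its variance is at most $d$. Let $\gamma(z) = \E(\zeta(z)-\zeta(0))^2$. For $|\vartheta|\leq\pi$ we have $n^{-1}\sum_{l\leq n}(1-\cos l\vartheta)\asymp\min(n^2\vartheta^2,1)$, and therefore
$$
\gamma \asymp \frac{\min(r,R)^2}{R^2}.
$$
Direct differentiation gives $|\nabla\gamma|\leq C\min(r,R)/R^2$, and $|\nabla^j\gamma|\leq Ch^{2-j}/R^2$ for $j\geq2$. Hence
\begin{equation} \label{e.gamma}
|\nabla^j\gamma|\leq C\gamma\,\br^{\,-j} \qquad \text{for } 0\leq j\leq4.
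\end{equation}

Let $U$ be uniform on $[0,2\pi)$ and independent of $\zeta$. Set $\Theta = \arccos(\theta/2)$ and
$$
\sigma_\theta(x) = \operatorname{sign}\cos\big(\Theta(x)+\zeta(x)+U\big).
$$
Averaging first in $U$ and then in $\zeta$, we get
$$
\E[\cos U\,\sigma_\theta(x)] = \frac2\pi\,\E\cos(\Theta(x)+\zeta(x)) = \frac1\pi e^{-\frac12\operatorname{Var}\zeta(0)}\,\theta(x),
$$
which is \eqref{e.mean}. The same order of averaging gives
$$
p_\theta(x,y) = P\big(\Theta(x)-\Theta(y),\gamma(x-y)\big), \qquad P(a,\gamma) = \frac1\pi\,\E\,\dist(a+\sqrt\gamma\,\xi,\,2\pi\Z).
$$
The function $P$ is the heat flow of a Lipschitz function. Thus $0 \leq P\leq|a|+\sqrt\gamma$, and
$$
|\partial_a^i\partial_\gamma^kP|\leq C\gamma^{(1-i-2k)/2} \qquad \text{for } 1 \leq i+k\leq4.
$$
The function $a(x,y) = \Theta(x)-\Theta(y)$ satisfies $|\nabla^ja|\leq C\sqrt\gamma\,\br^{\,-j}$ for $0\leq j\leq4$. Together with \eqref{e.gamma}, the chain rule gives $|\nabla^jp_\theta|\leq C\sqrt\gamma\,\br^{\,-j}$. This implies \eqref{e.p}.
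\end{proof}

By \eqref{e.green}, we have $|\nabla^jG|\leq Cr^{2-d-j}\1_{r\leq h}+CMh^{2-d-j}$. Combining this with \eqref{e.p} shows that
\begin{equation} \label{e.admissible}
cR\,G(x-y)\,p_\theta(x,y) \quad\text{and}\quad cR\,h^{2-d}\,p_\theta(x,y) \quad\text{are admissible kernels.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{t.stress}]
Order $\cF$, and let $\theta = \theta_X$ be its first element maximizing $|\cW_B(\theta)|$ for the configuration $X$. Take $X'$, $\zeta$ and $U$ independent of each other and of $X$, and perform the exchange with $\sigma = \sigma_{\theta_X}$. We write $\E'$ for the expectation over $(X',\zeta,U)$ with $X$ fixed, and $p = p_{\theta_X}$.

\emph{Step 1: recovering the stress.} By \eqref{e.Tdiff} and \eqref{e.mean},
$$
\E'\big[\cos U\,(T(Y)-T(Y'))\big] = \frac{c_*}2\,\E'\big\langle K_B(x-y)\theta(y),\,(X+X')\otimes(X-X')\big\rangle .
$$
The term $X'\otimes X'$ contributes a constant multiple of $\int\theta=0$, by translation invariance. The term $X'\otimes X$ contributes nothing, since $\E'X' = \rho\,dx$ and $\int K_B=0$. What remains is $X\otimes\mu$, which may be replaced by $\mu\otimes\mu$ because $\int K_B=0$. Hence
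\begin{equation} \label{e.step1}
c_*|\cW_B(\theta_X)| \leq \E'|T(Y)-T(Y')|.
\end{equation}

\emph{Step 2: the cost of the exchange.} The average of $\sigma(x)\sigma(y)-1$ over $(\zeta,U)$ is $-2p$, and $\E'\mu'=0$. So \eqref{e.cost} gives
$$
\E'\cC = -\tfrac12\big(\langle Gp,\mu\otimes\mu\rangle+\E'\langle Gp,\mu'\otimes\mu'\rangle\big),
$$
and \eqref{e.nu} gives the same formula for $\E'\nu^2$, with $p$ in place of $Gp$. The kernel $p$ depends on $X$, but Proposition \ref{p.forms} holds for all admissible kernels at once. By \eqref{e.admissible},
$$
|\E'\cC|\leq\frac CR\big(\cQ(X)+\E\cQ\big), \qquad \E'\nu^2\leq\frac{Ch^{d-2}}R\big(\cQ(X)+\E\cQ\big).
$$
Since $N/R\geq ch^{d-1}$, we conclude that
\begin{equation} \label{e.step2}
\|\E'\cC\|_2+\big\|\E'|\nu|\big\|_2\leq CN/R.
\end{equation}

\emph{Step 3: conclusion.} For fixed $(\zeta,U)$, the function $\sigma$ takes at most $|\cF|$ values. Proposition \ref{p.exchange} therefore gives $\E e^{\Xi_\sigma}\leq C|\cF|$. Consequently $\Xi_\sigma\leq N/R+\Xi'$ for a variable $\Xi'\geq0$ with $\E(\Xi')^2\leq C$. Apply $\E'$ to this inequality. Using \eqref{e.step1} and $\E\cH\leq0$, we obtain
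$$
c_*\beta t\,|\cW_B(\theta_X)| \leq (\Lambda_B)_+ + \frac NR + \E'\Xi' + C|\E'\cC| + C\E'|\nu| + Ct^2\big(\cH(X)_++N\big).
$$
By \eqref{e.step2}, \eqref{e.H} and $t^2=1/R$, the right side has $L^2$ norm at most $C\cK(A)N/R$. Dividing by $t$ and recalling Lemma \ref{l.generic} proves the theorem.
\end{proof}

\section{Gaussian Fluctuations}
In this section we deduce Theorem \ref{t.main}. We use the standard integration by parts identity for Coulomb gases, whose error term is the anisotropy of \cite{LS18,S23}. As in \cite{LLW19}, we combine it with Stein's method.

\subsection{The anisotropy.}
For a smooth vector field $\psi$ on $\T$, let
$$
\Ani[\psi] = \tfrac12\big\langle\nabla G(x-y)\cdot(\psi(x)-\psi(y)),\,\mu\otimes\mu\big\rangle .
$$

\begin{proposition} \label{p.ani}
Let $f$ have scale $R$, and let $\psi = \nabla f/(c_d\rho)$. Then
$$
\E|\Ani[\psi]|\leq C\cK(A)N_RR^{-5/2}.
$$
If $R=L$, the same bound holds for $\|\Ani[\psi]\|_2$.
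\end{proposition}
\begin{proof}
Let $\psi_1,\dots,\psi_{n^m}$ be the translates of $\psi$ by the vectors of $RA\Z^m$ modulo $LA\Z^m$. Their supports have disjoint interiors. For each choice of signs $\varepsilon\in\{-1,1\}^{n^m}$, set
$$
\Psi = \Psi_\varepsilon = R^2\sum_k\varepsilon_k\psi_k .
$$
This field takes values in $\R^m$, depends only on $x'$, and satisfies $|\nabla^j\Psi|\leq CR^{1-j}$ for $0\leq j\leq5$. We have
$$
\Ani[\Psi]-\sum_{j,l\leq m}\cW_{E_{jl}}(\partial_l\Psi_j) = \tfrac12\langle K,\mu\otimes\mu\rangle,
$$
where $K(x,y) = \nabla G(z)\cdot(\Psi(x)-\Psi(y))-K_{\nabla\Psi(y)}(z)$ and $z=x-y$.

Write $\dot S_B = \partial_\tau S_\tau|_{\tau=0}$, which is linear in $B$. By \eqref{e.green}, $K_B(z) = \chi_*(z)\,Bz\cdot\nabla\g(z)+\dot S_B(z)$. Therefore
\begin{align*}
K(x,y) ={}& \chi_*(z)\,\nabla\g(z)\cdot\big(\Psi(x)-\Psi(y)-\nabla\Psi(y)z\big)\\
&+(\g\nabla\chi_*+\nabla S_0)(z)\cdot\big(\Psi(x)-\Psi(y)\big)-\dot S_{\nabla\Psi(y)}(z).
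\end{align*}
Let $0\leq j\leq4$. By Taylor's formula, the $j$th derivatives of the first line are bounded by $CR^{-1}\br^{\,3-d-j}$. By \eqref{e.green}, those of the second line are bounded by
$$
CRMh^{1-d-j}\leq C\frac{M^2}h\,\br^{\,3-d-j}.
$$
Since $M^5\leq h$ by \eqref{e.M}, we have $M^2/h\leq L^{-1/2}\leq R^{-1/2}$. Thus $cR^{1/2}K$ is admissible, and
$$
|\langle K,\mu\otimes\mu\rangle|\leq CR^{-1/2}\cQ(X) \qquad\text{for every }\varepsilon.
$$

For fixed $j$ and $l$, the functions $c\,\partial_l(\Psi_\varepsilon)_j$ form a family to which Theorem \ref{t.stress} applies. Indeed, they have mean zero, and the logarithm of their number is at most $n^m\leq h\leq N/R$. Hence
$$
\Big\|R^2\sum_k|\Ani[\psi_k]|\Big\|_2 = \Big\|\max_\varepsilon\Ani[\Psi_\varepsilon]\Big\|_2\leq C\cK(A)NR^{-1/2}.
$$
The $n^m$ variables $\Ani[\psi_k]$ have the same law, and $N/n^m\leq N_R$. Taking expectations gives the first claim. When $R=L$ the sum has a single term, which gives the second.
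\end{proof}

\subsection{Integration by parts.}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $\psi = \nabla f/(c_d\rho)$, and abbreviate $s=s(f)$ and $W=\Fluct(f)$. Let $\partial_\psi = \sum_i\psi(x_i)\cdot\nabla_{x_i}$. Substituting $X=\mu+\rho\,dx$ in the formula for $\partial_\psi\cH$ gives
$$
\partial_\psi\cH = \Ani[\psi]-\rho\,\Fluct(G*\dv\psi) = \Ani[\psi]+W,
$$
because $G*\Delta f=-c_df$ up to a constant. We also have
$$
\partial_\psi W = \sum_i\psi(x_i)\cdot\nabla f(x_i) = \beta s^2+\Fluct(\psi\cdot\nabla f), \qquad \sum_i\dv\psi(x_i) = \Fluct(\dv\psi).
$$
The density $e^{-\beta\cH}$ is smooth on $\T^N$, since it vanishes to infinite order at collisions. For $u\in C^1(\R)$, integrating $\partial_\psi(u(W)e^{-\beta\cH})$ by parts therefore yields
\begin{equation} \label{e.ward}
\E\big[Wu(W)-s^2u'(W)\big] = \frac1\beta\,\E\big[u'(W)\,\Fluct(\psi\cdot\nabla f)\big]+\E\big[u(W)\,\mathcal R\big],
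\end{equation}
where $\mathcal R = \beta^{-1}\Fluct(\dv\psi)-\Ani[\psi]$. By \eqref{e.linear},
\begin{equation} \label{e.small}
\|\Fluct(\psi\cdot\nabla f)\|_2+\|\Fluct(\dv\psi)\|_2\leq CN_RR^{-4}.
\end{equation}

Let $w$ be a $1$-Lipschitz function on $\R$. The Stein equation
$$
s^2u'(a)-au(a) = w(a)-\E w(s\xi)
$$
has a solution $u\in C^1(\R)$ with $|u|\leq2$ and $|u'|\leq1/s$. This is \cite[Lemma 2.4]{CGS11} after rescaling. Insert this $u$ in \eqref{e.ward}. Since $s\geq1$, the bound \eqref{e.small} and Proposition \ref{p.ani} give
$$
|\E w(W)-\E w(s\xi)|\leq CN_RR^{-4}+2\,\E|\Ani[\psi]|\leq C\cK(A)N_RR^{-5/2}.
$$
Taking the supremum over $w$ proves \eqref{e.main}.

Finally, take $u(a)=a$ in \eqref{e.ward}. Since $\E\mu=0$, we get
$$
\big|\,\|W\|_2^2-s^2\big| = |\E[W\mathcal R]|\leq\|W\|_2\|\mathcal R\|_2,
$$
and hence $|\,\|W\|_2-s|\leq\|\mathcal R\|_2$. When $R=L$, this is at most $C\cK(A)N_RR^{-5/2}$ by \eqref{e.small} and Proposition \ref{p.ani}.
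\end{proof}

\begin{thebibliography}{BBNY19}

\bibitem[AHM11]{AHM11} Y.~Ameur, H.~Hedenmalm and N.~Makarov. Fluctuations of eigenvalues of random normal matrices. \emph{Duke Math. J.} 159 (2011), 31--81.

\bibitem[AS21]{AS21} S.~Armstrong and S.~Serfaty. Local laws and rigidity for Coulomb gases at any temperature. \emph{Ann. Probab.} 49 (2021), 46--121.

\bibitem[AW90]{AW90} M.~Aizenman and J.~Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990), 489--528.

\bibitem[BBNY19]{BBNY19} R.~Bauerschmidt, P.~Bourgade, M.~Nikula and H.-T.~Yau. The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem. \emph{Adv. Theor. Math. Phys.} 23 (2019), 841--1002.

\bibitem[BL26]{BL26} J.~Boursier and T.~Lebl\'e. Existence of a fluid phase for the two-dimensional one-component plasma. arXiv:2611.17174.

\bibitem[CGS11]{CGS11} L.~H.~Y.~Chen, L.~Goldstein and Q.-M.~Shao. \emph{Normal Approximation by Stein's Method}. Springer, 2011.

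\bibitem[GG98]{GG98} S.~Ghirlanda and F.~Guerra. General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity. \emph{J. Phys. A} 31 (1998), 9149--9155.

\bibitem[LLW19]{LLW19} G.~Lambert, M.~Ledoux and C.~Webb. Quantitative normal approximation of linear statistics of $\beta$-ensembles. \emph{Ann. Probab.} 47 (2019), 2619--2685.

\bibitem[LR26]{LR26} R.~Lachi\`eze-Rey. From smooth to discontinuous kernels: a variance transfer principle for hyperuniform processes. arXiv:2606.22940.

\bibitem[LS18]{LS18} T.~Lebl\'e and S.~Serfaty. Fluctuations of two dimensional Coulomb gases. \emph{Geom. Funct. Anal.} 28 (2018), 443--508.

\bibitem[M88]{M88} Ph.~A.~Martin. Sum rules in charged fluids. \emph{Rev. Mod. Phys.} 60 (1988), 1075--1127.

\bibitem[PS25]{PS25} L.~Peilen and S.~Serfaty. Local laws and fluctuations for super-Coulombic Riesz gases. Preprint, 2025.

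\bibitem[RV07]{RV07} B.~Rider and B.~Vir\'ag. The noise in the circular law and the Gaussian free field. \emph{Int. Math. Res. Not.} (2007), rnm006.

\bibitem[S23]{S23} S.~Serfaty. Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 59 (2023), 1074--1142.

\bibitem[Sh05]{Sh05} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).

\bibitem[T24]{T24} E.~Thoma. Overcrowding and separation estimates for the Coulomb gas. \emph{Comm. Pure Appl. Math.} 77 (2024).

\bibitem[T25]{T25} E.~Thoma. A maximum principle for the Coulomb gas: microscopic density bounds, confinement estimates, and high temperature limits. Preprint, 2025.

\bibitem[WZ26]{WZ26} Z.~Wang and X.~Zhao. Uniform partition-function estimates for Coulomb modulated energy at all positive temperatures. arXiv:2609.00867.

\end{thebibliography}

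\end{document}
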